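\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\diver}{div}
\newcommand{\norm}[2]{\left|#1\right|_{#2}}
\newcommand{\p}{\partial}
\newcommand{\rmd}{{\mathrm d}}
\newcommand{\rme}{{\mathrm e}}
\newcommand{\ddt}{\tfrac{\rmd}{\rmd t}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\clB}{{\mathcal B}}
\newcommand{\clD}{{\mathcal D}}
\newcommand{\clE}{{\mathcal E}}
\newcommand{\clH}{{\mathcal H}}
\newcommand{\clL}{{\mathcal L}}
\newcommand{\clO}{{\mathcal O}}
\newcommand{\clY}{{\mathcal Y}}
\newcommand{\clZ}{{\mathcal Z}}
\newcommand{\bfF}{{\mathbf F}}
\newcommand{\bfS}{{\mathbf S}}

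\begin{document}
\title{The linearization principle for compressible viscous flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the linearization method of hydrodynamic stability for the isentropic compressible Navier--Stokes equations with no-slip walls, in dimension $d\in\{2,3\}$ and for every adiabatic exponent $\gamma>d/2$. The reference flow is smooth and of arbitrary size. If its linearization is exponentially stable in $L^2$, then it attracts exponentially all finite energy weak solutions of the same mass that start close to it in energy. For steady and time-periodic flows the essential spectrum is always stable, so only eigenvalues have to be checked, and an unstable eigenvalue implies nonlinear instability. The proofs use a finite family of localized actuators, taken from feedback stabilization, although no control acts on the fluid.
\end{abstract}

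\maketitle

\section{Introduction}
Consider a smooth solution $(\rho,u)=(r,U)$ of the compressible Navier--Stokes system
\begin{subequations}\label{NS}
\begin{align}
&\p_t\rho+\diver(\rho u)=0,\label{NS1}\\
&\p_t(\rho u)+\diver(\rho u\otimes u)+\nabla\rho^\gamma=Lu+\rho f,\label{NS2}\\
&u|_{\p\Omega}=u_{\rm b},
\end{align}
\end{subequations}
in a bounded connected open set $\Omega\subset\bbR^d$, $d\in\{2,3\}$, with smooth boundary. The unknowns are the density $\rho\ge0$ and the velocity $u$. The viscous operator and the parameters are
\[
Lu\coloneqq\nu_1\Delta u+\nu_2\nabla\diver u,\qquad \nu_1>0,\quad\nu_2\ge0,\qquad\gamma>\tfrac d2 .
\]
A constant in front of the pressure $\rho^\gamma$ can be removed by rescaling the density. The motion is driven by the force $f$ and by the wall velocity $u_{\rm b}$, which is tangent to $\p\Omega$ and may vanish. We call $(r,U)$ the reference flow, and we require only the following.

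\begin{assumption}\label{A:ref}
The functions $r$ and $U$ have bounded continuous derivatives up to order three in $[0,\infty)\times\overline\Omega$, and $\inf r>0$.
\end{assumption}

In particular, the Reynolds and Mach numbers are arbitrary.

\subsection{Stability by linearization}
Let $(\rho,u)$ be another solution of \eqref{NS} with the same total mass. We describe its difference to the reference flow by
\[
w\coloneqq u-U,\qquad y=(y_1,y_2)\coloneqq(\rho-r,\rho w),\qquad s\coloneqq\rho/r,
\]
and we measure this difference by the relative energy
\begin{equation}\label{E}
E\coloneqq\int_\Omega\Bigl(\frac{|y_2|^2}{2\rho}+H\Bigr)\rmd x,\qquad H\coloneqq r^\gamma h(s),\qquad h(s)\coloneqq\frac{s^\gamma-1-\gamma(s-1)}{\gamma-1}.
\end{equation}
Dropping the terms of second order in $y$ leads to the linear system
\begin{subequations}\label{lin}
\begin{align}
&\p_ty_1+\diver(y_1U+y_2)=0,\\
&\p_ty_2+\diver(y_2\otimes U)+(y_2\cdot\nabla)U+\nabla(\gamma r^{\gamma-1}y_1)+y_1G=L(y_2/r),\qquad y_2|_{\p\Omega}=0,
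\end{align}
\end{subequations}
with $G\coloneqq(LU-\nabla r^\gamma)/r$. Let $S(t,t_0)$ be its solution operator in
\[
X\coloneqq\Bigl\{y\in L^2(\Omega)^{1+d}\Bigm|\int_\Omega y_1\,\rmd x=0\Bigr\}.
\]
It is common practice to decide the stability of a flow from the eigenvalues of \eqref{lin}. We prove that this is legitimate.
\begin{enumerate}
\item[(a)] If $S$ is exponentially stable, then $E(t)\le C\rme^{-\mu t}E(0)$ for every weak solution with small $E(0)$ (Theorem~\ref{T:stab}). The initial density may vanish on an open set and may be unbounded.
\item[(b)] For a steady or time-periodic flow, $S$ is exponentially stable as soon as all its eigenmodes decay (Corollary~\ref{C:ess}).
\item[(c)] For such a flow, a growing eigenmode implies instability in energy under arbitrarily small smooth perturbations (Theorem~\ref{T:instab}).
\end{enumerate}

The method comes from the work of Azmi, Fritz, and Rodrigues \cite{AFR} on the stabilization of Cahn--Hilliard equations to trajectories. They use enough localized actuators, and a monotone feedback of large gain, for the dissipation and the feedback together to absorb every term of lower order. We construct such a feedback for \eqref{lin}. It has finite rank, so switching it off does not move the essential spectrum, and (b) follows. For \eqref{NS} we make the corresponding estimate without any control, and leave on the right-hand side the term that a feedback would cancel. This term involves finitely many smooth averages of $y$, and these follow the linear dynamics up to a quadratic error, even for weak solutions.

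There are two obstacles which have no counterpart in \cite{AFR}. First, the density does not diffuse, so the energy production $\int H\diver U$ is not of lower order. Second, at a no-slip wall the relation between the pressure and $\diver w$ is nonlocal, and it has a sign only for square integrable pressures. Weak solutions are not known to have that integrability. Lemma~\ref{L:pressure} deals with this point.

\subsection{Previous literature}
For incompressible fluids the linearization principle goes back to Prodi \cite{Prodi}, Sattinger \cite{Sattinger}, and Yudovich \cite{Yudovich}; see also \cite{FPS}. Sattinger's theorem, which concerns weak solutions and the energy norm, is the model for ours. In that setting the linearized operator is a lower order perturbation of the Stokes operator.

The compressible system is quasilinear and only partly parabolic. Differentiating \eqref{NS1} produces the term $(\nabla U)^\top\nabla y_1$, while short waves of the density are damped only at a bounded rate. The usual estimates in Sobolev spaces of high order therefore call for a small $\nabla U$ or for a special geometry. Accordingly, the nonlinear stability theorems known to us concern states of rest \cite{MN,MP}, flows driven by small forces \cite{Valli,ST,Deguchi}, and parallel flows at small Reynolds and Mach numbers \cite{Kagei}; see also the monograph \cite{Padula}. A spectral hypothesis replaces smallness in the theory of viscous shocks \cite{MZ}, where the profile depends on one variable. Linear and nonlinear instability have been established for particular configurations \cite{KN,JTW}.

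For weak solutions, convergence to states of rest is proved in \cite{FP}, and exponential decay for bounded densities in \cite{FZZ}. Near a general smooth flow, the relative energy inequality \cite{FJN} gives estimates on bounded time intervals. The recent synchronization theorem \cite{Fei26}, in which nudging terms are added to the equations, also concerns bounded intervals. We are not aware of an earlier proof of (a), (b), or (c) for general flows of arbitrary size, whether the perturbations are weak or smooth.

Several of our tools are borrowed. Lemma~\ref{L:act} is a version of \cite[Lem.~2.2]{AFR}; the underlying mechanism appears earlier in \cite{FoiasProdi,AzouaniTiti,KRW}. The relative energy is that of \cite{FJN}. The cancellation of the viscous term against a renormalized continuity equation is the effective viscous flux identity \cite{Hoff,Lions,FNP}, and its formulation through the Lam\'e system is used in \cite{SWZ}. Testing with the Bogovskii operator is standard \cite{FNP,FZZ}. Lemma~\ref{L:pressure} imitates the proof of the Marcinkiewicz interpolation theorem, and is close in spirit to the nonlinear commutator estimates of \cite{IS}. The last step of the instability proof is the classical argument with an invariant cone.

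\subsection{Contents}
Section~\ref{S:setting} introduces the spaces, the weak solutions, and the actuators. The linearized system is stabilized in Section~\ref{S:lin}. Section~\ref{S:diff} contains the nonlinear estimates, from which the main theorems are deduced in Section~\ref{S:main}. Four auxiliary lemmas are proved in the appendix.

\subsection{Notation}
We write $\norm{\cdot}{j}$ for the norm of $L^j=L^j(\Omega)$, $j'$ for the conjugate exponent, $(v,z)\coloneqq\int_\Omega v\cdot z\,\rmd x$, and $\langle\sigma\rangle$ for the mean of $\sigma$ over $\Omega$. Integrals without a domain are over $\Omega$. The matrix $\nabla U$ has entries $\p_jU_i$, and $\diver(v\otimes z)_i=\sum_j\p_j(v_iz_j)$. Positive constants $c$ and $C$ may change from line to line. They may depend on $\Omega$, on the parameters, and on the reference flow, but never on the perturbed solution or on the initial time $t_0$. Spectra refer to complexified operators.

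\section{Functional setting and families of actuators}\label{S:setting}

\subsection{Function spaces}
We endow $V\coloneqq W^{1,2}_0(\Omega)^d$ with the scalar product
\[
(v,z)_V\coloneqq\nu_1(\nabla v,\nabla z)+\nu_2(\diver v,\diver z),
\]
and keep this notation for fields that do not vanish on $\p\Omega$. We fix $\vartheta>0$, as small as we wish, and define $\gamma_0\coloneqq\min\{\gamma,2\}$ and $q$ by $\frac1{\gamma_0}+\frac2q=1$. Since $\gamma_0>d/2$, we can choose $p<\infty$ such that
\begin{equation}\label{p}
\tfrac1q-\tfrac1p>\tfrac12-\tfrac1d,\qquad\gamma p'\le\gamma+\vartheta .
\end{equation}
Then $p>q\ge4$, the embedding $V\subset L^q$ is compact, and
\begin{equation}\label{sob}
\norm{\sigma v}{q}\le C\norm{\sigma}{p}\norm{v}{V},\qquad W^{1,l}\subset L^q\quad\mbox{for}\quad\tfrac1l\coloneqq\tfrac12+\tfrac1p .
\end{equation}

Two operators turn a scalar function $\sigma$ into a vector field vanishing on $\p\Omega$. The first is the solution operator $\clZ$ of the Lam\'e system, and the second is the Bogovskii operator $\clB$, applied after subtraction of the mean:
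\begin{equation}\label{ZB}
(\clZ\sigma,v)_V=(\sigma,\diver v)\quad\mbox{for all }v\in V,\qquad\qquad\diver\clB\sigma=\sigma-\langle\sigma\rangle .
\end{equation}
For $\clO\in\{\clZ,\clB\}$ and $1<j<\infty$, the operator and its transpose are bounded as maps
\begin{equation}\label{O}
\clO\colon L^j\to(W^{1,j}_0)^d,\qquad\clO^*\colon(L^j)^d\to W^{1,j}.
\end{equation}
For $\clZ$ this is elliptic regularity \cite{ADN}, because $\clZ^*=\diver(-L)^{-1}$. For $\clB$ see \cite{GHH}, where the second bound is stated in its dual form. The seminorm
\[
[\sigma]\coloneqq\norm{\clZ\sigma}{q}+\norm{\clB\sigma}{q}+|\langle\sigma\rangle|
\]
is thus built from operators that are compact on $L^2$.

\begin{lemma}\label{L:Z}
For all $t\ge0$ and $\sigma\in L^2$ we have $(r^{\gamma-1}\sigma,\diver\clZ\sigma)\ge c\norm{\sigma}{2}^2-C[\sigma]^2$.
\end{lemma}

\subsection{Weak solutions}
\begin{definition}\label{D:weak}
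A pair $(\rho,u)$ is a weak solution of \eqref{NS} if the following hold on each interval $I=(0,T)$.
\begin{enumerate}
\item[(i)] $0\le\rho\in C(\overline I,L^1)\cap L^\infty(I,L^\gamma)\cap L^{\gamma+\vartheta}(I\times\Omega)$, $w=u-U\in L^2(I,V)$, $\rho|u|^2\in L^\infty(I,L^1)$, and $\rho u$ is weakly continuous from $\overline I$ to $L^{2\gamma/(\gamma+1)}$.
\item[(ii)] Equation \eqref{NS2} holds in distributions. For $g(\rho)=\rho$, and for every $g\in C^1[0,\infty)$ that is constant near infinity, the equation
\begin{equation}\label{renorm}
\p_tg(\rho)+\diver(g(\rho)u)+(\rho g'(\rho)-g(\rho))\diver u=0
\end{equation}
holds with test functions in $C^1_{\rm c}(I\times\overline\Omega)$.
\item[(iii)] The energy $e\coloneqq\int(\frac12\rho|w|^2+\frac{\rho^\gamma}{\gamma-1})$ satisfies $\operatorname{ess\,lim\,sup}_{t\downarrow0}e(t)\le e(0)<\infty$ and, in distributions,
\begin{equation}\label{energy}
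\ddt e+(u,w)_V\le-(\rho^\gamma,\diver U)+(f-\p_tU-(u\cdot\nabla)U,\rho w).
\end{equation}
\end{enumerate}
\end{definition}

These are the renormalized finite energy solutions of Lions and Feireisl. If $u_{\rm b}=0$, testing \eqref{NS2} with $U$ shows that \eqref{energy} is the usual energy inequality, and for small $\vartheta$ solutions exist for all data of finite energy \cite{Lions,FNP,Fei04,NS04}. For moving walls see \cite{CJN,FN22}. Our proofs use neither existence nor uniqueness. We always assume that $\int\rho(0)=\int r(0)$, so that $\int y_1=0$ at all times.

\subsection{The actuators}
For an integer $M\ge2$, consider the cubes of the grid of mesh $1/M$ that lie in $\Omega$. To the $j$th cube we attach a regularized indicator function $\Phi_j^M$. It is smooth, takes values in $[0,1]$, has compact support inside the cube, and equals $1$ on the concentric cube smaller by the factor $1-1/M$. The orthogonal projection onto the span of these actuators is
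\[
P_M\sigma\coloneqq\sum_j\norm{\Phi_j^M}{2}^{-2}(\sigma,\Phi_j^M)\Phi_j^M .
\]
It acts on vectors componentwise, and it is bounded from $L^1$ to $L^2$.

\begin{lemma}\label{L:act}
For every $\varepsilon>0$ there are $M$ and $\lambda$ such that, for all $v\in V$ and $\sigma\in L^2$,
\[
\norm{v}{q}^2\le\varepsilon\norm{v}{V}^2+\lambda\norm{P_Mv}{2}^2,\qquad[\sigma]^2\le\varepsilon\norm{\sigma}{2}^2+\lambda\norm{P_M\sigma}{2}^2 .
\]
\end{lemma}

\subsection{The linearized system and its adjoint}
The adjoint of \eqref{lin} reads
\begin{subequations}\label{adj}
\begin{align}
&\p_t\alpha+U\cdot\nabla\alpha+\gamma r^{\gamma-1}\diver z-G\cdot z=0,\\
&\p_tz+(U\cdot\nabla)z-(\nabla U)^\top z+\nabla\alpha+r^{-1}Lz=0,\qquad z|_{\p\Omega}=0 .
\end{align}
\end{subequations}
For a bounded interval $I$, let $\clY(I)$ be the space of pairs $(\alpha,z)\in C(\overline I\times\overline\Omega)\cap W^{1,p}(I,L^p)$ with $\alpha\in L^\infty(I,W^{1,p})$ and $z\in L^p(I,W^{2,p}\cap W^{1,p}_0)$, with the sum of these norms.

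\begin{lemma}\label{L:lin}
For $y_0\in X$ and $t_0\ge0$, system \eqref{lin} has a unique solution $y=S(\cdot,t_0)y_0\in C([t_0,\infty),X)$ with $y(t_0)=y_0$ and $y_2\in L^2_{\rm loc}([t_0,\infty),V)$. We have $\|S(t,t_0)\|\le C\rme^{C(t-t_0)}$. If $y_0$ is smooth with compact support, then $y\in\clY(I)$ on bounded intervals.

For $\Theta\in C_{\rm c}^\infty(\Omega)^{1+d}$ and $0\le t_0<t_1\le t_0+T$, system \eqref{adj} has a solution with $(\alpha,z)(t_1)=\Theta$ whose norm in $\clY((t_0,t_1))$ is at most a constant $C_{T,\Theta}$.
\end{lemma}

Lemmas~\ref{L:Z}, \ref{A:act-ref}, and~\ref{L:lin} are proved in the appendix.

\section{Stabilization of the linearized system}\label{S:lin}
In this section $y$ denotes a solution of the linear system, and $w\coloneqq y_2/r$. For a continuous family $\bfF(t)$ of bounded operators on $X$, let $S_\bfF$ be the solution operator of \eqref{lin} with the feedback $\bfF y$ added to the right-hand side. Thus
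\begin{equation}\label{duhamel}
S_\bfF(t,t_0)y_0=S(t,t_0)y_0+\int_{t_0}^tS(t,t')\bfF(t')S_\bfF(t',t_0)y_0\,\rmd t' .
\end{equation}

\subsection{Feedback}
\begin{theorem}\label{T:feed}
There are $\mu>0$ and a continuous family $\bfF(t)$ of operators of finite rank such that $\|S_\bfF(t,t_0)\|\le C\rme^{-\mu(t-t_0)}$ for all $t\ge t_0\ge0$.
\end{theorem}

\begin{proof}
We start with a solution of the free system \eqref{lin} in the class $\clY$, and set
\[
E_0\coloneqq\tfrac12\int\bigl(r|w|^2+\gamma r^{\gamma-2}y_1^2\bigr),\qquad B_0\coloneqq\tfrac12\int y_1^2/r,\qquad\zeta\coloneqq\clZ y_1 .
\]
Test the two equations with $\gamma r^{\gamma-2}y_1$ and with $w$. The terms $(\gamma r^{\gamma-1}y_1,\diver w)$ cancel, and we get a constant $K$ such that
\[
\ddt E_0+\norm{w}{V}^2\le K\norm{y}{2}^2 .
\]
The first equation is equivalent to $r(\p_t+U\cdot\nabla)(y_1/r)=-\diver(rw)$. Hence, by \eqref{ZB},
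\[
\ddt B_0=-(w,\zeta)_V-(y_1/r,w\cdot\nabla r).
\]
It also gives $\norm{\p_t\zeta}{2}\le C\norm{y_1U+y_2}{2}$, by the bound for $\clZ^*$ in \eqref{O}. Testing the second equation with $\zeta$, we find
\[
\ddt(y_2,\zeta)\ge\gamma(r^{\gamma-1}y_1,\diver\zeta)-(w,\zeta)_V-C\norm{y}{2}\bigl(\norm{y_2}{2}+[y_1]\bigr).
\]
The viscous terms cancel in the difference of the last two relations. By Lemma~\ref{L:Z} and the Young inequality,
\[
\ddt\bigl(B_0-(y_2,\zeta)\bigr)\le-c\norm{y_1}{2}^2+C\bigl(\norm{y_2}{2}^2+[y_1]^2\bigr).
\]
For a large fixed $\kappa$, the quadratic form $Q\coloneqq E_0+\kappa(B_0-(y_2,\clZ y_1))$ therefore satisfies
\[
\ddt Q+\norm{w}{V}^2+\norm{y_1}{2}^2\le C\bigl(\norm{y_2}{2}^2+[y_1]^2\bigr),\qquad c\norm{y}{2}^2-C[y_1]^2\le Q\le C\norm{y}{2}^2 .
\]
Lemma~\ref{L:act}, with a small $\varepsilon$, gives $M$, $\lambda_0$, and $c_1>0$ such that
\[
\ddt Q+c_1\norm{y}{2}^2\le\lambda_0\norm{P_My}{2}^2,\qquad\|y\|_t^2\coloneqq Q+\lambda_0\norm{P_My}{2}^2\ge c_1\norm{y}{2}^2 .
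\]
The norms $\|\cdot\|_t$ come from scalar products $(\!(\cdot,\cdot)\!)_t$ on $X$. They depend continuously on $t$ and are uniformly equivalent to $\norm{\cdot}{2}$. Since the actuators are smooth with compact support, \eqref{lin} gives $\norm{\p_tP_My}{2}\le C\norm{y}{2}$. Consequently, for some $\mu>0$ and $\lambda>0$,
\begin{equation}\label{free}
\ddt\|y\|_t^2\le-2\mu\|y\|_t^2+2\lambda\norm{P_My}{2}^2 .
\end{equation}
By density, the integrated form of \eqref{free} holds for all data in $X$.

We define the monotone feedback by
\[
(\!(\bfF(t)y,\widetilde y)\!)_t\coloneqq-\lambda(P_My,P_M\widetilde y)\qquad\mbox{for all }y,\widetilde y\in X .
\]
It has finite rank. By \eqref{duhamel}, a closed-loop solution satisfies $y(t+\delta)=S(t+\delta,t)y(t)+\delta\bfF(t)y(t)+o(\delta)$ as $\delta\downarrow0$. The feedback thus cancels the last term of \eqref{free}, and the upper right derivative of the continuous function $\|y(t)\|_t^2$ is at most $-2\mu\|y(t)\|_t^2$. This proves the theorem.
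\end{proof}

\subsection{The essential spectrum}
If the reference flow has a period $T_*>0$, the eigenvalues of $S(T_*,0)$ are called its Floquet multipliers.

\begin{corollary}\label{C:ess}
Let the reference flow have period $T_*$. Then the essential spectral radius of $S(T_*,0)$ is less than $1$. The spectrum outside the open unit disc consists of finitely many multipliers of finite algebraic multiplicity. If there are none, then there is $\mu_0>0$ such that
\begin{equation}\label{linstab}
\|S(t,t_0)\|\le C\rme^{-\mu_0(t-t_0)}\qquad\mbox{for all }t\ge t_0\ge0 .
\end{equation}
\end{corollary}

\begin{proof}
The integral in \eqref{duhamel} maps weakly null sequences to strongly null sequences, by dominated convergence and because $\bfF(t')$ has finite rank. Hence $S(T_*,0)^n=S(nT_*,0)$ is a compact perturbation of an operator of norm at most $C\rme^{-\mu nT_*}$. The essential spectral radius is then at most $\rme^{-\mu T_*}$. Spectral points of larger modulus are isolated eigenvalues of finite algebraic multiplicity; see \cite[Ch.~IV]{EN}. If none has modulus at least $1$, the spectral radius is less than $1$, and \eqref{linstab} follows from periodicity and Lemma~\ref{L:lin}.
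\end{proof}

\section{Estimates for the difference to the reference flow}\label{S:diff}
From now on $(\rho,u)$ is a weak solution, and $w$, $y$, $s$, $E$, $H$ are as in the Introduction. We also set
\begin{equation}\label{pi}
\clH\coloneqq\int H,\qquad\varphi\coloneqq s^\gamma-1,\qquad\pi\coloneqq\rho^\gamma-r^\gamma=r^\gamma\varphi=\gamma r^{\gamma-1}y_1+(\gamma-1)H .
\end{equation}
The function $h$ is comparable to $(s-1)^2$ on $[0,2]$ and to $s^\gamma$ on $[2,\infty)$. Therefore
\begin{equation}\label{basic}
\norm{y_1}{\gamma_0}+\norm{\pi}{1}\le C\clH^{1/2}\quad\mbox{and}\quad\norm{\rho}{\gamma}\le C,\qquad\mbox{if }\clH\le1 .
\end{equation}
In general $y(t)\notin X$. We introduce its truncation
\[
y^\flat\coloneqq\bigl(y_11_{\{s\le2\}}-\langle y_11_{\{s\le2\}}\rangle,\ y_21_{\{s\le2\}}\bigr)\in X .
\]
Since $\int y_1=0$ and $2|y_2|\le|y_2|^2/\rho+\rho$, we have
\begin{equation}\label{flat}
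\norm{y^\flat}{2}^2+\norm{y-y^\flat}{1}\le CE .
\end{equation}

\subsection{The relative energy and the equations for the difference}
Test \eqref{NS1} with $\frac{\gamma}{\gamma-1}r^{\gamma-1}$ and use $\p_tr+U\cdot\nabla r=-r\diver U$. This gives
\[
\ddt(E-e)=(r^\gamma+\gamma r^{\gamma-1}y_1,\diver U)-(y_2,r^{-1}\nabla r^\gamma).
\]
We add \eqref{energy} and use $\p_tU+(U\cdot\nabla)U-f=G$, to arrive at
\begin{equation}\label{rel}
\ddt E\le\Gamma\coloneqq-\norm{w}{V}^2-(\gamma-1)(H,\diver U)-(\rho(w\cdot\nabla)U,w)-(y_1r^{-1}LU,w).
\end{equation}
Thus $E-\int_0^t\Gamma$ agrees almost everywhere with a nonincreasing function. Let $\clE$ be the left-continuous representative of $E$, with $\clE(0)\coloneqq E(0)$. Then
\[
E(t)\le\clE(t)\le\clE(t_0)+\int_{t_0}^t\Gamma\,\rmd t'\qquad\mbox{for all }t\ge t_0\ge0 .
\]
The first inequality holds because $y$ is weakly continuous in time and \eqref{E} is convex and lower semicontinuous. Differential inequalities that involve $\clE$ are meant in this integrated sense.

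As long as $\clE\le1$, \eqref{basic} gives $\Gamma\le-\frac12\norm{w}{V}^2+C_*E$ for some constant $C_*$. Since $\clE$ has no upward jumps, the Gronwall lemma shows that
\begin{equation}\label{gron}
\clE(t)+\tfrac12\int_{t_0}^t\norm{w}{V}^2\rmd t'\le\rme^{C_*T}\clE(t_0)\quad\mbox{for }t\in[t_0,t_0+T],\qquad\mbox{if }\clE(t_0)<\rme^{-C_*T}.
\end{equation}

Next we subtract the two continuity equations. We also test \eqref{NS2} with a field $z$, and subtract \eqref{NS1} tested with $U\cdot z$. The result is
\begin{subequations}\label{weak}
\begin{align}
\ddt(y_1,\alpha)&=(y_1,\p_t\alpha)+(y_1U+y_2,\nabla\alpha),\\
\ddt(y_2,z)&=(y_2,\p_tz+(u\cdot\nabla)z)-((y_2\cdot\nabla)U+y_1G,z)+(\pi,\diver z)-(w,z)_V .\label{weak2}
\end{align}
\end{subequations}
On a bounded interval $I$ we have $y\in L^2(I,L^{q'})$, and $\pi\in L^{p'}(I\times\Omega)$ by \eqref{p}. Moreover $\rho|w|^2\in L^2(I,L^{p'})$, by \eqref{sob} and the inequality $\int\rho|w|^2|\sigma|\le\norm{\sqrt\rho\,w}{2}\norm{\sqrt\rho}{2\gamma_0}\norm{\sigma w}{q}$. By mollification in time and density, \eqref{weak} therefore holds for all
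\begin{equation}\label{tests}
(\alpha,z)\in L^p\bigl(I,W^{1,p}\times(W_0^{1,p})^d\bigr)\cap W^{1,2}(I,L^q)\cap C(\overline I\times\overline\Omega),
\end{equation}
and the pairings on the left-hand side are absolutely continuous on $\overline I$.

\subsection{Test fields built from the density}
We call $b\in C^1[0,\infty)$ admissible if $|b(s)|+s|b'(s)|\le C_b(1+s)^{\gamma/p}$. The next lemma is proved in the appendix.

\begin{lemma}\label{L:renorm}
For admissible $b$, the function $\sigma\coloneqq rb(s)$ satisfies
\[
\p_t\sigma+\diver(\sigma u)=-(sb'(s)-b(s))\diver(rw),
\]
with test functions in $C^1_{\rm c}((0,\infty)\times\overline\Omega)$.
\end{lemma}

Note that $\diver U$ is absent from the right-hand side.

\begin{lemma}\label{L:mult}
Let $b$ be admissible with $b(1)=0$, let $\sigma=rb(s)$, and let $\zeta=\clO\sigma$ with $\clO\in\{\clZ,\clB\}$. On a bounded interval where $\clE\le1$, the function $(y_2,\zeta)$ is absolutely continuous and
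\[
\bigl|\ddt(y_2,\zeta)-(\pi,\diver\zeta)+(w,\zeta)_V\bigr|\le C_b\bigl(\norm{w}{q}+[\sigma]\bigr)\bigl(\clH^{1/2}+\norm{w}{V}\bigr).
\]
\end{lemma}

\begin{proof}
The constants in this proof depend on $b$. We have $|\sigma|^2+|\sigma|^p\le CH$, so that
\[
\norm{\sigma}{2}+\norm{\nabla\zeta}{2}\le C\clH^{1/2},\qquad\norm{\sigma}{p}+\norm{\nabla\zeta}{p}+\norm{sb'-b}{p}\le C .
\]
The right-hand side in Lemma~\ref{L:renorm} is bounded in $L^l$ by $C\norm{w}{V}$. Test that equation with $\clO^*v$, for smooth $v$. By \eqref{O} and \eqref{sob} we obtain $\norm{\p_t\zeta}{j}\le C(\norm{\sigma u}{j}+\norm{w}{V})$ for $j\in\{2,q\}$. Writing $u=U+w$ and using \eqref{sob} again, we see that $D\zeta\coloneqq\p_t\zeta+(u\cdot\nabla)\zeta$ satisfies
\[
\norm{D\zeta}{2}\le C(\clH^{1/2}+\norm{w}{V}),\qquad\norm{\p_t\zeta}{q}+\norm{D\zeta}{q}\le C(1+\norm{w}{V}).
\]
Furthermore, $\sigma$ is continuous in time with values in $L^4$, because $\rho\in C(\overline I,L^1)$ and $\sigma$ is bounded in $L^p$. Hence $\zeta$ is continuous, and we may take $z=\zeta$ in \eqref{weak2}. With $y_2=rw+y_1w$ and \eqref{basic},
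\begin{align*}
|(y_2,D\zeta)|&\le C\norm{w}{2}\norm{D\zeta}{2}+\norm{y_1}{\gamma_0}\norm{w}{q}\norm{D\zeta}{q}\le C\norm{w}{q}(\clH^{1/2}+\norm{w}{V}),\\
|((y_2\cdot\nabla)U+y_1G,\zeta)|&\le C\bigl(\norm{\rho}{\gamma_0}\norm{w}{q}+\norm{y_1}{\gamma_0}\bigr)\norm{\zeta}{q}\le C(\norm{w}{V}+\clH^{1/2})[\sigma].\qedhere
\end{align*}
\end{proof}

\subsection{The pressure term}
In view of Lemma~\ref{L:Z}, we would like to take $b=\varphi$ and $\clO=\clZ$. This $b$ is not admissible. A truncation at one level leaves a nonlocal error that has no sign and need not be small. We make the error small by averaging over many levels.

Let $k\ge2$ and $\theta\coloneqq1/p$. Choose a continuous function $\chi$ on $(0,\infty)$, supported in $[k,k^2]$, with $0\le\chi\le2/\log k$ and $\int_k^{k^2}\chi(\tau)\frac{\rmd\tau}\tau=1$. Define
\[
b_1(s)\coloneqq\varphi\int_k^{k^2}1_{\{\varphi\le\tau\}}\,\chi(\tau)\frac{\rmd\tau}\tau,\qquad b_2(s)\coloneqq\varphi\,\bigl(1+k^{-4}\varphi^2\bigr)^{(\theta-1)/2}.
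\]
Both functions are admissible and have the sign of $s-1$, and $b_1$ has compact support. We put
\[
\sigma_i\coloneqq rb_i(s),\qquad\sigma^\tau\coloneqq r\varphi1_{\{\varphi\le\tau\}},\qquad\clD\coloneqq(\pi,\sigma_2),\qquad\Sigma\coloneqq[\sigma_2]+\sup_{k\le\tau\le k^2}[\sigma^\tau].
\]
The function $\sigma_1$ is an average of the $\sigma^\tau$, so that $[\sigma_1]\le\Sigma$.

\begin{lemma}\label{L:pressure}
There are $c_0>0$ and $C_0>0$, independent of $k$, such that at every time with $\pi\in L^{p'}$,
\begin{align}
&(\pi,\diver\clZ\sigma_1)\ge c_0\int_{\{\varphi\le k\}}H-C_0\Sigma^2-\frac{C_0}{\log k}\clD,\label{pr1}\\
&\clD\ge c_0k\int_{\{\varphi>k\}}H,\qquad\clD\ge c_0\norm{\sigma_2}{2}^2 .\label{pr2}
\end{align}
\end{lemma}

\begin{proof}
We have $\clD=\int r^{\gamma+1}\varphi b_2$ and
\begin{equation}\label{phib}
\varphi b_2\ge b_2^2,\qquad\varphi b_2\ge2^{-1/2}|\varphi|^{1+\theta}\min\{|\varphi|,k^2\}^{1-\theta}.
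\end{equation}
Where $\varphi>k$, the last expression is at least $2^{-1/2}k\varphi\ge ckh$. This proves \eqref{pr2}.

For $\tau\in[k,k^2]$ we split $\pi=r^{\gamma-1}\sigma^\tau+\pi1_{\{\varphi>\tau\}}$. By Lemma~\ref{L:Z} and the inequality $\varphi^2\ge ch$,
\[
(r^{\gamma-1}\sigma^\tau,\diver\clZ\sigma^\tau)\ge c\int_{\{\varphi\le k\}}H-C\Sigma^2 .
\]
The exponents $1+\theta$ and $p+1$ are conjugate, and $\{\varphi\le\tau\}=\{|\varphi|\le\tau\}$ because $\varphi\ge-1$. By \eqref{O} and the Young inequality,
\begin{align*}
|(\pi1_{\{\varphi>\tau\}},\diver\clZ\sigma^\tau)|&\le C\norm{\varphi1_{\{\varphi>\tau\}}}{1+\theta}\norm{\varphi1_{\{|\varphi|\le\tau\}}}{p+1}\\
&\le C\int\Bigl(\tau^{1-\theta}|\varphi|^{1+\theta}1_{\{\varphi>\tau\}}+\tau^{1-p}|\varphi|^{p+1}1_{\{|\varphi|\le\tau\}}\Bigr).
\end{align*}
At each point of $\Omega$, the integral of the last bracket over $[k,k^2]$ with respect to $\rmd\tau/\tau$ is at most
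\[
\tfrac1{1-\theta}|\varphi|^{1+\theta}\min\{|\varphi|,k^2\}^{1-\theta}+\tfrac1{p-1}\varphi^21_{\{|\varphi|\le k^2\}}\le C\varphi b_2,
\]
by \eqref{phib}. We integrate against $\chi(\tau)\,\rmd\tau/\tau$ and use $\chi\le2/\log k$ to obtain \eqref{pr1}.
\end{proof}

\subsection{Decay up to finitely many averages}
We come to the nonlinear counterpart of \eqref{free}. We denote the amplitude of the difference by $A(t)\coloneqq\clE(t)^{1/2}$.

\begin{theorem}\label{T:decay}
There are $M$, $\mu>0$, $\delta>0$, and $C$ such that, if $\clE\le\delta$ on $[t_0,t]$, then
\[
A(t)\le C\Bigl(\rme^{-\mu(t-t_0)}A(t_0)+\sup_{t_0\le t'\le t}\rme^{-\mu(t-t')}\norm{P_My(t')}{2}\Bigr).
\]
\end{theorem}

\begin{proof}
We assume $\delta\le1$, and write $\zeta_1\coloneqq\clZ\sigma_1$, $\zeta_2\coloneqq\clB\sigma_2$, and
\[
R\coloneqq(\norm{w}{q}+\Sigma)(\clH^{1/2}+\norm{w}{V}).
\]

\emph{Step 1: three differential inequalities.}
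By \eqref{rel} and \eqref{basic}, with $K\coloneqq(\gamma-1)\sup|\diver U|$,
\begin{equation}\label{d1}
\ddt\clE+\norm{w}{V}^2\le K\clH+CR .
\end{equation}

Let $\beta(s)\coloneqq s\int_1^sb_1(\xi)\xi^{-2}\rmd\xi$ and $B\coloneqq\int r\beta(s)$. Then $s\beta'-\beta=b_1$. The same formula with $\varphi$ in place of $b_1$ gives $h$, hence $0\le\beta\le h$. Since $\beta'(s)=\int_1^sb_1'(\xi)\xi^{-1}\rmd\xi$ and $\gamma>1$, we have $\beta\in C^1[0,\infty)$. For large $s$ we have $\beta(s)=\beta_\infty s$ with a constant $\beta_\infty$. Apply Lemma~\ref{L:renorm} to $\beta(s)-\beta_\infty s$. Conservation of mass and \eqref{ZB} give
\[
\ddt B=-(b_1,\diver(rw))=-(w,\zeta_1)_V-(b_1,w\cdot\nabla r).
\]
The viscous term cancels against the one in Lemma~\ref{L:mult}, so that
\begin{equation}\label{d2}
\ddt\bigl(B-(y_2,\zeta_1)\bigr)\le-(\pi,\diver\zeta_1)+C_kR .
\end{equation}

Finally, $(\pi,\diver\zeta_2)=\clD-\langle\sigma_2\rangle\int\pi\ge\clD-CR$ by \eqref{basic}, and $\norm{\zeta_2}{V}^2\le C\clD$ by \eqref{pr2}. Lemma~\ref{L:mult} and the Young inequality give a constant $K_1>0$, independent of $k$, with
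\begin{equation}\label{d3}
-\ddt(y_2,\zeta_2)\le-\tfrac12\clD+K_1\norm{w}{V}^2+C_kR .
\end{equation}

\emph{Step 2: the Lyapunov functional.}
Set $\eta\coloneqq1/(2K_1)$ and $\kappa\coloneqq(K+2)/c_0$. Then fix $k$ so large that $\kappa C_0/\log k\le\eta/4$ and $\eta c_0k/4\ge K+2$. Lemma~\ref{L:pressure} yields
\[
\kappa(\pi,\diver\zeta_1)+\tfrac\eta2\clD\ge(K+2)\clH-\kappa C_0\Sigma^2 .
\]
From here on the constants may depend on $k$. We define
\[
\clL\coloneqq\clE+\kappa\bigl(B-(y_2,\zeta_1)\bigr)-\eta(y_2,\zeta_2).
\]
By \eqref{d1}--\eqref{d3} we have $\ddt\clL+\frac12\norm{w}{V}^2+2\clH\le C(R+\Sigma^2)$, and therefore
\begin{equation}\label{d4}
\ddt\clL+\tfrac14\norm{w}{V}^2+\clH\le C\bigl(\norm{w}{q}^2+\Sigma^2\bigr).
\end{equation}
Also $|(y_2,\zeta_i)|^2\le2E\norm{\rho}{\gamma_0}\norm{\zeta_i}{q}^2\le C\clE\Sigma^2$. Thus, at all times,
\begin{equation}\label{d5}
\tfrac34\clE-C\Sigma^2\le\clL\le C(\clE+\Sigma^2).
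\end{equation}

\emph{Step 3: the actuators.}
Let $\sigma$ be $\sigma_2$ or one of the $\sigma^\tau$. Then $\sigma^2+|\sigma-\gamma y_1|\le CH$ pointwise. We apply Lemma~\ref{L:act} to $\sigma$ and to $rw=y_2-y_1w$. Since $P_M$ is bounded from $L^1$ to $L^2$, and $\norm{y_1w}{1}\le C\clH^{1/2}\norm{w}{V}$, we find
\[
\Sigma^2\le(C\varepsilon+C_\varepsilon\delta)\clH+C_\varepsilon\norm{P_My}{2}^2,\qquad
\norm{w}{q}^2\le(C\varepsilon+C_\varepsilon\delta)\norm{w}{V}^2+C_\varepsilon\norm{P_My}{2}^2 .
\]
The first inequality holds at all times and the second almost everywhere. We also have $\Sigma^2\le C\clH$. We choose $\varepsilon$ small, which fixes $M$, and then $\delta$ small. Now \eqref{d4} and \eqref{d5} become, for some $\lambda$,
\[
\ddt\clL+\tfrac18\norm{w}{V}^2+\tfrac12\clH\le\lambda\norm{P_My}{2}^2,\qquad\tfrac12\clE-\lambda\norm{P_My}{2}^2\le\clL\le C\clE .
\]
Almost everywhere $\clE=E\le C(\clH+\norm{w}{V}^2)$. Hence $\ddt\clL+4\mu\clL\le\lambda\norm{P_My}{2}^2$ for some $\mu>0$. Integration gives
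\[
\clE(t)\le C\rme^{-4\mu(t-t_0)}\clE(t_0)+C\norm{P_My(t)}{2}^2+C\int_{t_0}^t\rme^{-4\mu(t-t')}\norm{P_My(t')}{2}^2\rmd t',
\]
which implies the statement.
\end{proof}

\subsection{Comparison with the linearized dynamics}
\begin{lemma}\label{L:compare}
Let $T>0$ and $\Theta\in C_{\rm c}^\infty(\Omega)^{1+d}$. If $\clE(t_0)<\rme^{-C_*T}$, then
\[
\bigl|\bigl(y(t_1)-S(t_1,t_0)y^\flat(t_0),\Theta\bigr)\bigr|\le C_{T,\Theta}\,A(t_0)^2\qquad\mbox{for all }t_1\in[t_0,t_0+T].
\]
\end{lemma}

\begin{proof}
For $t_1=t_0$ this follows from \eqref{flat}. Otherwise, let $\Psi=(\alpha,z)$ be the solution of \eqref{adj} with $\Psi(t_1)=\Theta$, from Lemma~\ref{L:lin}. It belongs to the class \eqref{tests}. In \eqref{weak} we insert $u=U+w$, the last expression for $\pi$ in \eqref{pi}, and $-(w,z)_V=(y_2-y_1w,r^{-1}Lz)$. All linear terms cancel by \eqref{adj}, and there remains
\[
\ddt(y,\Psi)=(\rho w,(w\cdot\nabla)z)+(\gamma-1)(H,\diver z)-(y_1w,r^{-1}Lz).
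\]
Since $p>q>d$, the right-hand side is bounded in modulus by $C(E+E^{1/2}\norm{w}{V})\norm{z}{W^{2,p}}$. By \eqref{gron},
\[
|(y(t_1),\Theta)-(y(t_0),\Psi(t_0))|\le C_{T,\Theta}\,\clE(t_0).
\]
As $\Psi(t_0)$ is bounded, \eqref{flat} lets us replace $y(t_0)$ by $y^\flat(t_0)$. Finally, $(y^\flat(t_0),\Psi(t_0))=(S(t_1,t_0)y^\flat(t_0),\Theta)$ by the duality between \eqref{lin} and \eqref{adj}.
\end{proof}

\begin{corollary}\label{C:step}
There are $\mu>0$ and $C_1$ with the following property. For every $T>0$ and every bounded operator $\Pi$ of finite rank on $X$, there is $\delta>0$ such that, if $A(t_0)\le\delta$ and $t_1=t_0+T$, then
\begin{align}
&A(t_1)\le C_1\Bigl(\rme^{-\mu T}A(t_0)+\sup_{t_0\le t\le t_1}\rme^{-\mu(t_1-t)}\norm{S(t,t_0)y^\flat(t_0)}{2}\Bigr),\label{step1}\\
&\norm{\Pi\bigl(y^\flat(t_1)-S(t_1,t_0)y^\flat(t_0)\bigr)}{2}\le A(t_0).\label{step2}
\end{align}
\end{corollary}

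\begin{proof}
For small $\delta$, Theorem~\ref{T:decay} applies on $[t_0,t_1]$, by \eqref{gron}. Lemma~\ref{L:compare}, used for each actuator and each component, gives
\[
\norm{P_My(t)}{2}\le\norm{S(t,t_0)y^\flat(t_0)}{2}+C_TA(t_0)^2 .
\]
We obtain \eqref{step1} as soon as $C_T\delta\le\rme^{-\mu T}$.

Let $v\coloneqq y^\flat(t_1)-S(t_1,t_0)y^\flat(t_0)$. By \eqref{flat}, \eqref{gron}, and Lemma~\ref{L:compare}, we have $\norm{v}{2}\le C_TA(t_0)$, and $|(v,\Theta)|\le C_{T,\Theta}A(t_0)^2$ for $\Theta\in C^\infty_{\rm c}(\Omega)^{1+d}$. By density there is a finite sum $\widetilde\Pi=\sum_i(\cdot,\Theta_i)x_i$, with such functions $\Theta_i$ and with $x_i\in X$, for which $\|\Pi-\widetilde\Pi\|\le1/(2C_T)$. Then $\norm{\Pi v}{2}\le\frac12A(t_0)+C_{T,\Pi}A(t_0)^2$, and \eqref{step2} follows for small $\delta$.
\end{proof}

\section{Stability and instability of the reference flow}\label{S:main}

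\subsection{Main results}
The first theorem allows any dependence of the reference flow on time.

\begin{theorem}\label{T:stab}
Let Assumption~\ref{A:ref} hold, and let the linearized system satisfy \eqref{linstab} for some $\mu_0>0$. Then there are $\delta_0>0$, $\mu_1>0$, and $C$ such that every weak solution of \eqref{NS} with $\int\rho(0)=\int r(0)$ and $E(0)\le\delta_0$ satisfies
\[
E(t)+\int_t^\infty\norm{u-U}{V}^2\rmd t'\le C\rme^{-\mu_1t}E(0)\qquad\mbox{for all }t\ge0 .
\]
\end{theorem}

\begin{proof}
By \eqref{linstab} and \eqref{flat}, the right-hand side of \eqref{step1} is at most $C_2\rme^{-\min\{\mu,\mu_0\}T}A(t_0)$, with $C_2$ independent of $T$. Fix $T$ so that this is at most $\frac12A(t_0)$. Let $\delta$ be given by Corollary~\ref{C:step} with $\Pi=0$, and take $\delta_0<\min\{\delta^2,\rme^{-C_*T}\}$. By induction, $A(nT)\le2^{-n}A(0)$ for all $n$. It remains to apply \eqref{gron} on each interval $[nT,(n+1)T]$ and to sum.
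\end{proof}

\begin{theorem}\label{T:instab}
Let Assumption~\ref{A:ref} hold. Let the reference flow have period $T_*$ and a Floquet multiplier of modulus greater than $1$. Then there is a closed proper subspace $X_0\subset X$ with the following property. For every $\overline y\in C^\infty_{\rm c}(\Omega)^{1+d}\cap(X\setminus X_0)$ there are $\delta_0>0$ and $C$ such that, for all small $\varepsilon>0$, every weak solution with $y(0)=\varepsilon\overline y$ satisfies
\[
E(t)>\delta_0\qquad\mbox{for some }t\le C|\log\varepsilon| .
\]
\end{theorem}

\begin{proof}
Let $\Pi$ be the spectral projection of $S(T_*,0)$ for the multipliers of modulus greater than $1$. It is real and nonzero, and it has finite rank by Corollary~\ref{C:ess}. We set $X_0\coloneqq\ker\Pi$. The spectral radius of $S(T_*,0)$ on $X_0$ is at most $1$. Hence there are $\omega>0$, $c_2>0$, and $C$ such that, for every positive multiple $T$ of $T_*$, all $t\in[0,T]$, and all $x\in\Pi X$,
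\[
\|S(t,0)(1-\Pi)\|\le C\rme^{\omega T},\qquad\norm{S(T,0)x}{2}\ge c_2\rme^{2\omega T}\norm{x}{2},\qquad\norm{S(t,0)x}{2}\le C\norm{S(T,0)x}{2}.
\]
Write $\bfS\coloneqq S(T,0)$, $A_n\coloneqq A(nT)$, and $x_n\coloneqq\Pi y^\flat(nT)$, and let $\delta$ be given by Corollary~\ref{C:step}. By periodicity and \eqref{flat}, if $A_n\le\delta$ then
\begin{equation}\label{rec}
A_{n+1}\le C_2\bigl(\rme^{\omega T}A_n+\norm{\bfS x_n}{2}\bigr),\qquad\norm{x_{n+1}-\bfS x_n}{2}\le A_n,
\end{equation}
where $C_2$ does not depend on $T$.

For small $\varepsilon$ we have $y^\flat(0)=\varepsilon\overline y$ and $A_0\le C\varepsilon\norm{\overline y}{2}$. Since $\Pi\overline y\ne0$, there is $N\ge4C_2$, independent of $\varepsilon$ and $T$, such that
\begin{equation}\label{cone}
A_n\le N\norm{x_n}{2}
\end{equation}
holds for $n=0$. We now fix $T$ with $c_2\rme^{\omega T}\ge\max\{2N,4\}$, which also fixes $\delta$.

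Suppose that \eqref{cone} holds for some $n$ and that $A_n\le\delta$. Then $\rme^{\omega T}A_n\le\frac12\norm{\bfS x_n}{2}$, and \eqref{rec} gives
\[
\norm{x_{n+1}}{2}\ge\tfrac12\norm{\bfS x_n}{2}\ge2\norm{x_n}{2},\qquad A_{n+1}\le2C_2\norm{\bfS x_n}{2}\le N\norm{x_{n+1}}{2}.
\]
Thus \eqref{cone} persists, and $\norm{x_n}{2}\ge2^n\varepsilon\norm{\Pi\overline y}{2}$, until $A_n$ exceeds $\delta$. On the other hand $\norm{x_n}{2}\le CA_n$, by \eqref{flat}. So $A_n>\delta$ for some $n$ with $1\le n\le C|\log\varepsilon|$. Since $\clE$ is left-continuous and equals $E$ almost everywhere, we have $E(t)>\delta^2$ for some $t\le nT$.
\end{proof}

For a steady flow, we call $\Lambda\in\mathbb C$ an eigenvalue if \eqref{lin} has a solution $\rme^{\Lambda t}\overline y$, with $\overline y\ne0$ in the complexification of $X$.

\begin{corollary}\label{C:steady}
Let $(r,U)$ be a steady solution of \eqref{NS} of class $C^3(\overline\Omega)$, with $r>0$ in $\overline\Omega$. If all eigenvalues have negative real part, then the conclusion of Theorem~\ref{T:stab} holds. If some eigenvalue has positive real part, then the conclusion of Theorem~\ref{T:instab} holds.
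\end{corollary}

\begin{proof}
The operators $S(t,0)$ form a strongly continuous semigroup. By the spectral mapping theorem for the point spectrum \cite[Thm.~IV.3.7]{EN}, the nonzero eigenvalues of $S(1,0)$ are the numbers $\rme^\Lambda$. We apply Corollary~\ref{C:ess} and the two theorems with $T_*=1$.
\end{proof}

\subsection{On the assumptions}
The critical case, in which the largest real part of an eigenvalue is zero, is not covered. Linearization does not decide it even for ordinary differential equations. The condition on the mass is necessary for convergence, because mass is conserved. The power law for the pressure is used in Lemma~\ref{L:pressure}, through the factorization $\pi=r^\gamma\varphi(s)$. We make no claim about other pressure laws, heat conducting gases, or permeable walls.

\appendix
\section{Proofs of auxiliary results}

\subsection{Proof of Lemma~\ref{L:Z}}
Let $\zeta=\clZ\sigma$, so that $\norm{\zeta}{V}\le C\norm{\sigma}{2}$. Taking $v=r^{\gamma-1}\zeta$ in \eqref{ZB}, we get
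\[
(r^{\gamma-1}\sigma,\diver\zeta)=(\zeta,r^{\gamma-1}\zeta)_V-(\sigma,\zeta\cdot\nabla r^{\gamma-1})\ge c\norm{\zeta}{V}^2-C\norm{\sigma}{2}\norm{\zeta}{2}.
\]
Taking $v=\clB\sigma$, we get $\norm{\sigma-\langle\sigma\rangle}{2}^2=(\zeta,\clB\sigma)_V\le C\norm{\zeta}{V}\norm{\sigma-\langle\sigma\rangle}{2}$. Hence $\norm{\sigma}{2}\le C(\norm{\zeta}{V}+[\sigma])$. Since $\norm{\zeta}{2}\le C[\sigma]$, the Young inequality ends the proof.\qed

\subsection{Proof of Lemma~\ref{L:act}}
\makeatletter\protected@edef\@currentlabel{\noexpand\ref{L:act}}\makeatother\label{A:act-ref}
Let $x_j$ be the centers of the cubes. For $\sigma\in C_{\rm c}(\Omega)$, the functions $\sum_j\sigma(x_j)\Phi_j^M$ tend to $\sigma$ in $L^2$ as $M\to\infty$. Therefore $P_M\to1$ strongly in $L^2$, and the convergence is uniform on compact sets.

By the Ehrling lemma, $\norm{v}{q}^2\le\frac\varepsilon2\norm{v}{V}^2+C_\varepsilon(\norm{P_Mv}{2}^2+\norm{(1-P_M)v}{2}^2)$. The unit ball of $V$ is compact in $L^2$, so $C_\varepsilon\norm{(1-P_M)v}{2}^2\le\frac\varepsilon2\norm{v}{V}^2$ for all large $M$. This gives the first inequality.

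If $J$ is one of the three compact operators that define $[\,\cdot\,]$, then $\|J(1-P_M)\|=\|(1-P_M)J^*\|\to0$. The second inequality follows, for all large $M$, from $[\sigma]\le[(1-P_M)\sigma]+C\norm{P_M\sigma}{2}$.\qed

\subsection{Proof of Lemma~\ref{L:lin}}
Write \eqref{lin} in the unknowns $(\alpha,z)=(y_1,y_2/r)$, and reverse time in \eqref{adj}. Both systems take the form
\[
\p_t\alpha\pm U\cdot\nabla\alpha+a_0\alpha=D_1z,\qquad r\p_tz-Lz+D_2z=D_3\alpha,\qquad z|_{\p\Omega}=0,
\]
where the $D_i$ are differential operators of first order in $x$. Their coefficients and $a_0$ are bounded together with their first derivatives.

Let $I$ be an interval of length $\ell\le1$, and let $(\alpha_0,z_0)$ be the initial data. Since $U$ is tangent to $\p\Omega$, the method of characteristics solves the first equation for given $z$, with
\[
\norm{\alpha}{L^\infty(I,W^{1,p})}\le C\bigl(\norm{\alpha_0}{W^{1,p}}+\ell^{1/p'}\norm{z}{L^p(I,W^{2,p})}\bigr).
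\]
Maximal regularity for parabolic systems \cite{DHP} solves the second equation for given $\alpha$, and for $z_0$ vanishing on $\p\Omega$, with
\[
\norm{z}{L^p(I,W^{2,p})}+\norm{\p_tz}{L^p(I,L^p)}+\norm{z}{C(\overline I,W^{2-2/p,p})}\le C\bigl(\norm{z_0}{W^{2-2/p,p}}+\norm{\alpha}{L^\infty(I,W^{1,p})}\bigr).
\]
By Assumption~\ref{A:ref}, the constants do not depend on $I$. The composition of the two solution maps is a contraction for a small fixed $\ell$. Iteration over consecutive intervals gives the statements on $\clY$; continuity on $\overline I\times\overline\Omega$ follows from $p>d$.

The same argument works with $\alpha\in C(\overline I,L^2)$ and $z\in L^2(I,V)\cap C(\overline I,L^2)$, if maximal regularity is replaced by the energy estimate for a source in $L^2(I,V')$. It gives existence, uniqueness, and the exponential bound in $L^2$. The mean of $y_1$ is conserved.\qed

\subsection{Proof of Lemma~\ref{L:renorm}}
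For a product $\Xi(t,x,\rho)=\psi(t,x)g(\rho)$, with $\psi$ a test function and $g$ constant near infinity, equation \eqref{renorm} says that
\[
\int_0^\infty\!\!\int\bigl(\p_t\Xi+u\cdot\nabla_x\Xi-(\rho\,\p_\rho\Xi-\Xi)\diver u\bigr)\,\rmd x\,\rmd t=0 .
\]
Here the partial derivatives of $\Xi$ are evaluated at $(t,x,\rho(t,x))$. Let $\Xi$ be any $C^1$ function with compact support in $(0,\infty)\times\overline\Omega\times[0,\infty)$. It is a limit in $C^1$ of finite sums of such products, all supported in one compact set. The identity therefore holds for $\Xi$.

If $b$ has compact support, we take $\Xi=\psi\,rb(\rho/r)$. Since $\p_tr+u\cdot\nabla r+r\diver u=\diver(rw)$, the integrand becomes
\[
\sigma(\p_t\psi+u\cdot\nabla\psi)-\psi\,(sb'-b)\diver(rw),
\]
as claimed. For a general admissible $b$, we apply this to $b(s)\phi(s/n)$, where $\phi$ is a smooth cutoff equal to $1$ near $0$. These functions are admissible with a common constant, and $(1+s)^{\gamma/p}$ is bounded in $L^p$ locally in time. Dominated convergence lets us send $n\to\infty$.\qed

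\end{document}
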